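# Focusing Gibbs measures from the canonical Bose gas in two and three dimensions, and the sharp threshold for Newtonian attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive renormalised Hartree Gibbs measures on $\mathbb T^2$ and $\mathbb T^3$ from the Bose gas with fixed particle number, or with a rough number cut-off. The pair interaction may have either sign and may be singular. For an attractive singularity $-\kappa/|x|$ in three dimensions we find the exact critical coupling $\kappa_c=8\pi/\sqrt{3e_{\rm P}}$, where $e_{\rm P}$ is the Pekar constant. Below $\kappa_c$, the partition function and all reduced density matrices converge. Above $\kappa_c$, the classical measure is not normalisable and the quantum relative partition function grows exponentially in the particle number.

## 1. Introduction

### 1.1 Previous results

Focusing Gibbs measures have so far been derived from many-body quantum mechanics only in one dimension. Rout and Sohinger [19] treated smooth mass cut-offs. Lü, Nam and Zhu [11] reached the optimal threshold of Oh, Sosoe and Tolomeo [18] for $\Phi^6_1$, and Farhat and Rout [4] allowed a rough quantum cut-off. Dinh and Rougerie [3] treated the one-dimensional canonical ensemble. In all these cases the mass is finite. The problem with a renormalised mass is posed in [3] and [4], and [4] singles out nonlocal interactions in higher dimensions.

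In dimensions two and three, the known derivations are grand-canonical and defocusing. Lewin, Nam and Rougerie [8] and Fröhlich, Knowles, Schlein and Sohinger [5] treated bounded interactions of positive type. Sohinger [20] allowed some unbounded ones for a modified Gibbs state. Nam, Zhu and Zhu [15] treated $\hat w(k)=\langle k\rangle^{-\beta}$ on $\mathbb T^2$ for $3/2<\beta\le2$. Local defocusing limits appear in [6, 9, 13, 14].

On the classical side, the local focusing $\Phi^4_2$ measure does not exist [2]. Bourgain [1] constructed focusing Hartree measures with a cut-off on the renormalised mass, requiring $\beta>2$ on $\mathbb T^3$. Oh, Okamoto and Tolomeo [17] showed, for real fields, that the Coulomb case $\beta=2$ is critical: the measure exists for sufficiently small coupling and does not exist for sufficiently large coupling. They did not determine the threshold.

### 1.2 Setting

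Let $d\in\{2,3\}$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $h=1-\Delta$. Momenta $k,q$ range over $2\pi\mathbb Z^d$, and $h_k=1+|k|^2$. The interaction is $w=\sum_k\hat w(k)e^{ikx}$, where $\hat w$ is real and even and
$$|\hat w(k)|\le C|k|^{-\beta},\qquad \beta>0\ \text{ if } d=2,\qquad \beta=2\ \text{ if } d=3. \tag{1.1}$$
We take $\hat w(0)=0$, since at fixed particle number this mode only adds a constant.

For an inverse temperature $\varepsilon>0$ put
$$c_\varepsilon(k)=\frac{\varepsilon}{e^{\varepsilon h_k}-1}\le c_0(k):=\frac1{h_k},\qquad \varrho_\varepsilon=\sum_kc_\varepsilon(k),\qquad B_\varepsilon(k)=\sum_qc_\varepsilon(q)c_\varepsilon(q+k).$$
The last definition is also used for $\varepsilon=0$.

**Quantum model.** On $\mathfrak H_N=L^2_{\rm sym}(\mathbb T^{dN})$ let $H=H_0+V$ (a form sum), with
$$H_0=\varepsilon\sum_i h_{x_i},\qquad V=\varepsilon^2\sum_{i<j}w(x_i-x_j)-E_\varepsilon,\qquad E_\varepsilon=\tfrac12\sum_k\hat w(k)B_\varepsilon(k).$$
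Set $Z_N=\operatorname{Tr}e^{-H}$, $Z_N^0=\operatorname{Tr}e^{-H_0}$, $\Gamma_N=e^{-H}/Z_N$, $\Gamma^0_N=e^{-H_0}/Z^0_N$ and $\Xi=\sum_NZ_N^0$. The rescaled reduced density matrices of a state $\Gamma$ are
$$\gamma^{(n)}_\Gamma=\varepsilon^n\tfrac{N!}{(N-n)!}\operatorname{Tr}_{n+1,\dots,N}\Gamma .$$
We consider sequences $(\varepsilon,N)$ with
$$\varepsilon\to0,\qquad \varepsilon N-\varrho_\varepsilon\to m\in\mathbb R. \tag{1.2}$$
For $d=3$ this is the critical window $T=T_c(1+O(N^{-1/3}))$ of Bose–Einstein condensation.

**Classical model.** For $\varepsilon\ge0$ let $\mu_\varepsilon$ be the law of $u=\sum u_ke^{ikx}$, where the $u_k$ are independent centred complex Gaussians of variance $c_\varepsilon(k)$. Put
$$M(u)=\sum_k\big(|u_k|^2-c_0(k)\big),\qquad \rho_k(u)=\sum_qu_{q+k}\bar u_q,$$
$$W_{\varepsilon,R}=\tfrac12\sum_{0<|k|\le R}\hat w(k)\big(|\rho_k|^2-B_\varepsilon(k)\big).$$
Let $W_\varepsilon=\lim_{R\to\infty}W_{\varepsilon,R}$ and $W=W_0$. Let $\nu_m$ be $\mu_0$ conditioned on $M=m$. These objects are constructed in Section 2. Set $z(m)=\int e^{-W}d\nu_m$.

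**The threshold.** For $F\in H^1(\mathbb R^3)$ let $\mathcal D(F)=\iint|F(x)|^2|F(y)|^2|x-y|^{-1}dx\,dy$. Define
$$e_{\rm P}=\sup_{\|F\|_2=1}\big(\mathcal D(F)-\|\nabla F\|_2^2\big),\qquad \kappa_c=\frac{8\pi}{\sqrt{3e_{\rm P}}}.$$
This is the Pekar problem [10]. Numerically $e_{\rm P}\approx0.1085$ [12], so $\kappa_c\approx44.05$. For $d=3$ let
$$\kappa(w)=\limsup_{|k|\to\infty}\frac{|k|^2}{4\pi}\max(-\hat w(k),0).$$
The periodic Newton and Yukawa potentials with singularity $-\kappa/|x|$ have $\kappa(w)=\kappa$.

### 1.3 Results

Let $P_u$ be the orthogonal projection onto $u^{\otimes N}$, and let $U_\varepsilon(u)=\operatorname{Tr}(VP_u)$.

**Theorem 1.** *Assume (1.1), and if $d=3$ assume $\kappa(w)<\kappa_c$. Then $z(m)<\infty$ for every $m\in\mathbb R$, and along every sequence (1.2):*

*(a) $Z_N/Z_N^0\to z(m)$.*

*(b) For every $n\ge1$, in Hilbert–Schmidt norm,*
$$\gamma^{(n)}_{\Gamma_N}\to\frac1{z(m)}\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,e^{-W(u)}d\nu_m(u).$$

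*(c) $\|\Gamma_N-\tilde\Gamma_N\|_1\to0$, where $\tilde\Gamma_N$ is the state proportional to*
$$\int|u^{\otimes N}\rangle\langle u^{\otimes N}|\,e^{-\|u\|_2^2/\varepsilon-U_\varepsilon(u)}d\mu_\varepsilon(u).$$

**Theorem 2.** *Let $d=3$ and $|k|^2\hat w(k)\to-4\pi\kappa$ with $\kappa>\kappa_c$. Then $z(m)=\infty$ for every $m$, and $\liminf N^{-1}\log(Z_N/Z_N^0)>0$ along every sequence (1.2).*

**Corollary 3 (rough cut-offs).** *Let $\chi\ge0$ be bounded, compactly supported and Riemann integrable, with $\int\chi>0$. Under the assumptions of Theorem 1,*
$$\Xi^{-1}\sum_N\chi(\varepsilon N-\varrho_\varepsilon)Z_N\to\int\chi(M)e^{-W}d\mu_0<\infty .$$
*The density matrices of the state proportional to $\bigoplus_N\chi(\varepsilon N-\varrho_\varepsilon)e^{-H}$ converge in Hilbert–Schmidt norm to those of the probability measure proportional to $\chi(M)e^{-W}d\mu_0$. Under the assumptions of Theorem 2, the left side tends to $\infty$ and the right side is infinite.*

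A zero mode of the interaction can be restored by including the factor $e^{-\hat w(0)m^2/2}$ in $\chi(m)$.

To our knowledge, this is the first derivation in dimension $d\ge2$ of a focusing measure, and the first from the canonical ensemble. The value $\kappa_c$ is new even for the classical measure. Theorem 1 also covers the repulsive three-dimensional Coulomb potential at every coupling, and every $\beta>0$ in two dimensions. We do not decide the endpoint $\kappa=\kappa_c$.

### 1.4 Method

The main step is Lemma 3.2, which bounds the attractive gas by an ideal gas in a *time-independent* Gaussian potential. The threshold then comes from comparing the Gaussian tail of that potential's binding energy with the cost of shifting the chemical potential. Density matrices are controlled through the total spin of two replicas.

Several ideas come from earlier work. Gaussian upper symbols were used for these limits by Liang [9]. Lemma 4.1 singles out one particle, as Lévy-Leblond does in [7]. Proposition 4.4 follows Nelson's argument [16]. The last step of Section 6 is an argument of [8]. Section 7 refines the mass-compensation idea of [17].

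## 2. The ideal gas

We fix a sequence (1.2) and take $\varepsilon$ small. Constants never depend on $\varepsilon$, on frequency cut-offs $R,\Lambda\ge2\pi$, or on moment exponents $p$. If $d=2$ we may assume $\beta<1$. For operators, $\|\cdot\|_p$ is the Schatten norm. A subscript $R$ on $w$, $V$ or $E_\varepsilon$ means that $\hat w$ is restricted to $|k|\le R$. Put
$$\ell=\log(1/\varepsilon),\qquad R_*=\varepsilon^{-1/2}\ell^2 .$$

### 2.1 Elementary bounds

Both $\varrho_\varepsilon$ and $\varepsilon N$ are of order $\ell$ if $d=2$, and of order $\varepsilon^{-1/2}$ if $d=3$. Also $B_0(k)\le C|k|^{-2}\log|k|$ if $d=2$, and $B_0(k)\le C|k|^{-1}$ if $d=3$. These bounds and Hölder's inequality give
$$\sum_{|k|>R}\hat w^2B_0\le CR^{-\beta},\qquad\sum_{|k|\le R}|\hat w|B_0\le C\log R,\qquad\sup_q\sum_{k\ne0}|k|^{-3\beta/4}c_0(q+k)<\infty. \tag{2.1}$$
Since $\sum_kB_\varepsilon(k)=\varrho_\varepsilon^2$, we have for $\Lambda\ge R_*$ and all $R\le\infty$
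$$\varrho_\varepsilon^2R_*^{-\beta}\le C\ell^{-4},\qquad|E_{\varepsilon,\Lambda}-E_{\varepsilon,R_*}|\le C\ell^{-4},\qquad|E_{\varepsilon,R}|\le C\ell. \tag{2.2}$$

For a real potential $\sigma$ and $s\ge0$ let $T_s(\sigma)=(h+s)^{-1/2}\sigma(h+s)^{-1/2}$. Then
$$\|T_s(\sigma)\|_2^2=\sum_k|\hat\sigma(k)|^2B^{(s)}(k),\qquad B^{(s)}(k):=\sum_q\frac1{(h_q+s)(h_{q+k}+s)}\le B_0(k), \tag{2.3}$$
and $\sup_kB^{(s)}(k)\to0$ as $s\to\infty$.

In particular $\pm w\le Ch$ and $\pm(w-w_R)\le CR^{-\beta/2}h$. So $H$ is well defined. By min–max, for fixed $\varepsilon,N,\lambda$,
$$\operatorname{Tr}e^{-H_0-\lambda V_R}\to\operatorname{Tr}e^{-H_0-\lambda V}\qquad(R\to\infty). \tag{2.4}$$

### 2.2 Conditioning through the zero mode

On a probability space with measure $\mathbb P$ and expectation $\mathbb E$, take independent standard complex Gaussians $\xi_k$. Take also an independent variable $S$ such that $S/\varepsilon$ has the Gamma law with parameter $N+1$. Define
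$$a_\varepsilon=S-\sum_{k\neq0}c_\varepsilon(k)|\xi_k|^2\quad(\varepsilon>0),\qquad a_0=m+1-\sum_{k\ne0}c_0(k)(|\xi_k|^2-1).$$
For $\varepsilon\ge0$ set
$$D_\varepsilon=\frac{e^{-a_\varepsilon/c_\varepsilon(0)}}{c_\varepsilon(0)}\mathbf 1_{a_\varepsilon>0}\le2,\qquad u^\varepsilon=\sqrt{(a_\varepsilon)_+}\,\frac{\xi_0}{|\xi_0|}+\sum_{k\ne0}\sqrt{c_\varepsilon(k)}\,\xi_ke^{ikx}.$$
Let $\nu^\varepsilon$ be the law of $u^\varepsilon$ under $D_\varepsilon\,d\mathbb P/\mathbb ED_\varepsilon$.

Under $\mu_0$, the variable $|u_0|^2$ is exponential and independent of the other modes. The change of variable $|u_0|^2\mapsto M$ shows that $f(m):=\mathbb ED_0$ is the density of $M$, and that $\nu_m:=\nu^0$ is the conditional law. We have $f(m)>0$ because $\sum c_0(k)=\infty$.

The free grand-canonical state is the $\mu_\varepsilon$-average of the coherent states at $u/\sqrt\varepsilon$ (the Glauber–Sudarshan formula). Project it onto $\mathfrak H_N$ and change variables $|u_0|^2\mapsto S=\|u\|_2^2$. This gives
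$$\frac{Z_N^0}{\Xi}\Gamma_N^0=\int e^{-\|u\|_2^2/\varepsilon}\frac{\|u\|_2^{2N}}{\varepsilon^NN!}P_u\,d\mu_\varepsilon=\varepsilon\,\mathbb E[D_\varepsilon P_{u^\varepsilon}].$$

Since $\varepsilon^2N\to0$ and $\sum c_0^2<\infty$, we have $a_\varepsilon\to a_0$ in every $L^p$. The variable $a_0$ has no atoms, so $D_\varepsilon\to D_0$ in probability. Hence
$$\Gamma_N^0=\int P_u\,d\nu^\varepsilon,\qquad\frac{Z_N^0}{\varepsilon\,\Xi}\to f(m)>0. \tag{2.5}$$
Likewise $W_{\varepsilon,R}(u^\varepsilon)\to W_{0,R}(u^0)$ in every $L^p$, for fixed $R$.

**Lemma 2.1.** *Let $\varepsilon\ge0$ and $p\ge2$. If $F$ lies in the Wiener chaoses of $\mu_\varepsilon$ of order at most $n$, then $\|F\|_{L^p(\nu^\varepsilon)}\le C_np^{n/2}\|F\|_{L^2(\mu_\varepsilon)}$. Moreover, for $\Lambda\ge R$,*
$$\|W_{\varepsilon,R}\|_{L^p(\nu^\varepsilon)}\le Cp^2,\qquad\|W_{\varepsilon,\Lambda}-W_{\varepsilon,R}\|_{L^p(\nu^\varepsilon)}\le Cp^2R^{-\beta/4}. \tag{2.6}$$

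*Proof.* Write $F=\sum_{i+j\le n}u_0^i\bar u_0^jF_{ij}$, where $F_{ij}$ has order at most $n-i-j$ in the other modes. This formula defines $F$ also $\nu^0$-almost everywhere. Equivalence of norms on polynomials in $u_0,\bar u_0$ gives $\|F_{ij}\|_{L^2}\le C_n\|F\|_{L^2}$. Now use $D_\varepsilon^{1/p}|u_0|^{i+j}\le C_np^{(i+j)/2}$ and Gaussian hypercontractivity.

For a Gaussian field with any even covariance $0\le c\le c_0$, and for $k\ne0$, Wick's rule gives
$$|\rho_k|^2-\mathbb E|\rho_k|^2=\,:\!|\rho_k|^2\!:+\sum_q\big(c(q+k)+c(q-k)\big):\!|u_q|^2\!:.$$
Hence, for finite symmetric sets $\mathcal K\not\ni0$,
$$\operatorname{Var}\sum_{k\in\mathcal K}\hat w|\rho_k|^2\le C\sum_{k\in\mathcal K}\hat w^2B_0^2+C\sum_qc_0(q)^2\Big(\sum_{k\in\mathcal K}|\hat w(k)|c_0(q+k)\Big)^2. \tag{2.7}$$
With (2.1), this proves (2.6). ∎

In particular $W_{0,2^j}$ converges almost surely under $\mu_0$ and under every $\nu_m$. Its limit defines $W$.

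For $\varepsilon>0$ put $\alpha=\varepsilon^2N(N-1)/S^2$. Then, with $S=\|u\|_2^2$,
$$U_\varepsilon=\alpha W_\varepsilon+(\alpha-1)E_\varepsilon . \tag{2.8}$$
The moments of the Gamma law give $\|\alpha-1\|_p\le CpN^{-1/2}$ and $\|\varepsilon N/S\|_p\le C$ for $2\le p\le N/10$.

### 2.3 Particle positions

By (2.5), the positions $x=(x_1,\dots,x_N)$ in the state $\Gamma_N^0$ can be sampled in two steps. First draw $u$ from $\nu^\varepsilon$. Then draw the $x_i$ independently with density $\pi_u=|u|^2/S$.

**Lemma 2.2.** *For $R\le R_*$ and $2\le p\le\varepsilon^{-1/2}$, we have $\|V_R(x)-W_{\varepsilon,R}(u)\|_p\le Cp^C\varepsilon^{1/5}$.*

*Proof.* Let $g=w_R*\pi_u$ and $\bar g=\int g\pi_u$, and set $w^c(x,y)=w_R(x-y)-g(x)-g(y)+\bar g$. Then
$$V_R(x)=\alpha W_{\varepsilon,R}+(\alpha-1)E_{\varepsilon,R}+\varepsilon^2(N-1)\sum_i\big(g(x_i)-\bar g\big)+\varepsilon^2\sum_{i<j}w^c(x_i,x_j).$$
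The sum of the first two terms differs from $W_{\varepsilon,R}$ by $O(p^C\ell N^{-1/2})$ in $L^p$. For the other terms we use Burkholder's inequality $\|\sum_{j\le N}d_j\|_p\le Cp\sqrt N\max_j\|d_j\|_p$ for martingale differences.

At each point $y$, the variable $Sg(y)=\sum_{|k|\le R}\hat w(k)\rho_ke^{iky}$ has squared $L^2(\mu_\varepsilon)$ norm $\sum_{|k|\le R}\hat w^2B_\varepsilon\le C$. The variable $|u(y)|^2$ has $L^2(\mu_\varepsilon)$ norm $\sqrt2\varrho_\varepsilon$. By Lemma 2.1 and Hölder's inequality,
$$\|g(x_1)\|_p\le\frac{Cp^C}{\varepsilon N},\qquad\big\|\,\|\pi_u\|_{L^2(\mathbb T^d)}\big\|_p\le Cp^C .$$
So the third term is $O(p^C\varepsilon\sqrt N)=O(p^C\varepsilon^{1/4})$.

For the last term take $d_j=\sum_{i<j}w^c(x_i,x_j)$. Given $u$ and $x_j$, the summands are independent and centred. They are bounded by $4\|w_R\|_\infty$ and have variance at most $4\|w_R\|_4^2\|\pi_u\|_2$.

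By (1.1), $\|w_R\|_2\le CR^{3-d}$ and $\|w_R\|_\infty\le CR^{4-d}$, so $\|w_R\|_4\le CR^{7/2-d}$. Bernstein's inequality now bounds the last term by
$$Cp^C\varepsilon^2\big(NR_*^{7/2-d}+\sqrt NR_*^{4-d}\big)\le Cp^C\varepsilon^{1/4}\ell^C.\qquad∎$$

## 3. Two bounds on partition functions

Define
$$I(s)=\sum_k\Big(\frac s{h_k}-\log\Big(1+\frac s{h_k}\Big)\Big),\qquad\text{so that}\qquad I'(s)=\sum_k\frac s{h_k(h_k+s)}.$$
As $s\to\infty$, comparison with integrals gives
$$I(s)\asymp s\log s\quad(d=2),\qquad I'(s)\sim\frac{\sqrt s}{4\pi},\quad I(s)\sim\frac{s^{3/2}}{6\pi}\quad(d=3). \tag{3.1}$$
Write $Z_n[\sigma]=\operatorname{Tr}_{\mathfrak H_n}\exp(-\varepsilon\sum_i(h-\sigma)_{x_i})$.

**Lemma 3.1.** *Let $\sigma$ be a real trigonometric polynomial of mean zero. Suppose $T_s(\sigma)\le1-\eta$, with $s\ge0$ and $0<\eta<1$. Then for $n\le N$,*
$$Z_n[\sigma]\le CZ_N^0\exp\Big(Cs+I(s)+\frac1{2\eta}\|T_s(\sigma)\|_2^2\Big).$$

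*Proof.* For a one-body operator $A>0$ let $\Xi(A)=\det(1-e^{-\varepsilon A})^{-1}$. In the corresponding grand-canonical state, the occupation of the lowest mode is geometric and independent of the others. So each value of the total particle number has probability at most $\varepsilon\inf\operatorname{spec}A$. That is,
$$\operatorname{Tr}_{\mathfrak H_n}e^{-\varepsilon\sum_iA_{x_i}}\le\varepsilon\,(\inf\operatorname{spec}A)\,\Xi(A). \tag{3.2}$$
Take $A=h+s-\sigma>0$. Testing on constants gives $\inf\operatorname{spec}A\le1+s$. Hence $Z_n[\sigma]\le\varepsilon(1+s)e^{\varepsilon sN}\Xi(A)$.

The function $G(t)=\log t-\log(1-e^{-\varepsilon t})$ is concave, because $G''(t)=\varepsilon^2/(4\sinh^2(\varepsilon t/2))-t^{-2}<0$. Also $G'(h_k)=c_0(k)-c_\varepsilon(k)$.

Compress all operators to finitely many Fourier modes and apply Klein's inequality
$$\operatorname{Tr}[G(A)-G(h)-G'(h)(A-h)]\le0 .$$
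Both $\sigma$ and $T=T_s(\sigma)$ have zero diagonal in the Fourier basis, and $\det A=\det(h+s)\det(1-T)$. So the compressed quantities satisfy
$$\log\frac{\Xi(A)}{\Xi(h)}\le-s\varrho_\varepsilon+I(s)+\operatorname{Tr}[-\log(1-T)-T].$$
Use $-\log(1-t)-t\le t^2/(2\eta)$ for $t\le1-\eta$, and remove the compression by min–max. The claim follows from (1.2) and (2.5). ∎

Let $\mathsf S$ denote von Neumann entropy and $\mathcal H$ relative entropy. Monotonicity of relative entropy has the following consequence. If $Q_x$ are states, $\pi$ is a probability measure and $F$ is a probability density for $\pi$, then
$$\mathcal H\Big(\int FQ_x\,d\pi\,\Big|\int Q_x\,d\pi\Big)\le\int F\log F\,d\pi. \tag{3.3}$$

**Lemma 3.2 (static Hubbard–Stratonovich inequality).** *Let $X:\mathbb T^{dN}\to\mathbb R^n$ be smooth and symmetric in the particles. Let $y$ be a standard Gaussian vector in $\mathbb R^n$, and write $|\nabla X|^2=\sum_{i,a}|\nabla_{x_i}X_a|^2$. Then*
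$$\operatorname{Tr}e^{-H_0+|X|^2/2}\le\exp\Big(\frac\varepsilon4\sup|\nabla X|^2\Big)\,\mathbb E_y\operatorname{Tr}e^{-H_0+y\cdot X}.$$

*Proof.* Let $\Gamma$ be the Gibbs state of $H_0-|X|^2/2$, with expectation $\langle\cdot\rangle$. Put
$$\theta_y=e^{y\cdot X/2-|X|^2/4},\qquad r(y)=\langle\theta_y^2\rangle,\qquad\Gamma_y=\theta_y\Gamma\theta_y/r(y).$$
Then $\mathbb E_y\theta_y^2=1$, $\mathbb E_y[y\theta_y^2]=X$ and $\mathbb E_y|\nabla\theta_y|^2=|\nabla X|^2/4$. The IMS localisation formula therefore gives
$$\mathbb E_y\big[r\operatorname{Tr}(-H_0+y\cdot X)\Gamma_y\big]=\big\langle-H_0+|X|^2-\tfrac\varepsilon4|\nabla X|^2\big\rangle. \tag{3.4}$$

The state $\Gamma_y'=\Gamma^{1/2}\theta_y^2\Gamma^{1/2}/r(y)$ has the same nonzero spectrum as $\Gamma_y$, and $\mathbb E_y[r\Gamma'_y]=\Gamma$. Thus
$$\mathsf S(\Gamma)-\mathbb E_y[r\,\mathsf S(\Gamma_y)]=\mathbb E_y[r\,\mathcal H(\Gamma_y'|\Gamma)].$$
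Write $\Gamma=\sum_j\lambda_j|\Psi_j\rangle\langle\Psi_j|$ and $\psi_x=\sum_j\lambda_j^{1/2}\overline{\Psi_j(x)}\Psi_j$. Then
$$\Gamma=\int|\psi_x\rangle\langle\psi_x|\,dx,\qquad\Gamma'_y=\int\frac{\theta_y(x)^2}{r(y)}|\psi_x\rangle\langle\psi_x|\,dx .$$
Apply (3.3) with $d\pi=\|\psi_x\|^2dx$, the position distribution of $\Gamma$. We obtain
$$\mathsf S(\Gamma)-\mathbb E_y[r\,\mathsf S(\Gamma_y)]\le\mathbb E_y\big\langle\theta_y^2\log(\theta_y^2/r)\big\rangle=\tfrac12\langle|X|^2\rangle-\mathbb E_y[r\log r]. \tag{3.5}$$

By Jensen's inequality and the Gibbs variational principle,
$$\log\mathbb E_y\operatorname{Tr}e^{-H_0+y\cdot X}\ge\mathbb E_y\Big[r\Big(\operatorname{Tr}(-H_0+y\cdot X)\Gamma_y+\mathsf S(\Gamma_y)-\log r\Big)\Big].$$
By (3.4) and (3.5), the right side is at least
$$\big\langle-H_0+\tfrac12|X|^2\big\rangle+\mathsf S(\Gamma)-\tfrac\varepsilon4\sup|\nabla X|^2 .$$
The first two terms sum to $\log\operatorname{Tr}e^{-H_0+|X|^2/2}$. ∎

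## 4. Exponential integrability below the threshold

Call $\lambda>0$ *admissible* if $d=2$, or if $d=3$ and $\lambda\kappa(w)<\kappa_c$. Under the assumptions of Theorem 1, some $\lambda>1$ is admissible.

Let $\mathbb Q$ be the Feynman–Kac probability measure of the free canonical gas, on paths $\omega:[0,1]\to\mathbb T^{dN}$ that close up to a permutation. Each $\omega_\tau$ has the law described in Section 2.3. With $Y_R=\int_0^1V_R(\omega_\tau)\,d\tau$,
$$\mathbb Q[e^{-\lambda Y_R}]=\operatorname{Tr}e^{-H_0-\lambda V_R}/Z_N^0 .$$
Minkowski's inequality and Lemmas 2.1 and 2.2 give a $\theta>0$ such that
$$\|Y_\Lambda-Y_R\|_{L^p(\mathbb Q)}\le Cp^CR^{-\theta}\qquad(R\le\Lambda\le R_*,\ \ 2\le p\le\varepsilon^{-1/2}). \tag{4.1}$$

**Lemma 4.1 (high frequencies).** *For every fixed $r>0$, $\ \sup_{\Lambda\ge R_*}\mathbb Q[e^{r|Y_\Lambda-Y_{R_*}|}]\to1$.*

*Proof.* Let $v=\pm\ell^{3/2}(w_\Lambda-w_{R_*})$ and $\sigma=\varepsilon Nv/2$. On symmetric functions, $H_0-\varepsilon^2\sum_{i<j}v(x_i-x_j)$ has the same quadratic form as
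$$\varepsilon h_{x_1}+\varepsilon\sum_{j\ge2}\big(h_{x_j}-\sigma(x_j-x_1)\big).$$
By min–max, enlarging the Hilbert space to $L^2(\mathbb T^d)\otimes\mathfrak H_{N-1}$ increases the partition function. The Golden–Thompson inequality and translation invariance then give
$$\operatorname{Tr}e^{-H_0+\varepsilon^2\sum_{i<j}v(x_i-x_j)}\le\operatorname{Tr}(e^{-\varepsilon h})\,Z_{N-1}[\sigma].$$

By (2.1)–(2.3), $\|T_0(\sigma)\|_2^2\le C\ell^3\varrho_\varepsilon^2R_*^{-\beta}\le C/\ell$. Lemma 3.1 with $s=0$ and $\eta=1/2$ bounds the right side by $C\varepsilon^{-d/2}Z_N^0$. Together with (2.2), this gives
$$\mathbb Q\big[\exp(\ell^{3/2}|Y_\Lambda-Y_{R_*}|)\big]\le Ce^{d\ell/2}.$$
Raise this to the power $r\ell^{-3/2}$ and use Jensen's inequality. ∎

Put $v_k=\lambda\max(-\hat w(k),0)$, and define
$$\mathcal B_s=\{\psi\in H^1(\mathbb T^d):\langle\psi,(h+s)\psi\rangle\le1\},\qquad\Sigma_s=\sup_{\psi\in\mathcal B_s}\sum_kv_k|\rho_k(\psi)|^2.$$

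**Lemma 4.2.** *If $\lambda$ is admissible, then $\limsup_{s\to\infty}2\Sigma_sI(s)<1$.*

*Proof.* On $\mathcal B_s$ we have $|\rho_k(\psi)|\le\|\psi\|_2^2\le1/s$.

If $d=2$, also $\sum_k|\rho_k|^2=\|\psi\|_4^4\le C/s$. Splitting the sum at $|k|=\sqrt s$ gives $\Sigma_s\le Cs^{-1-\beta/2}$, which suffices by (3.1).

Let $d=3$. By scaling, $\mathcal D(F)\le2\sqrt{e_{\rm P}}\|\nabla F\|_2\|F\|_2^3$. Since $ab^3\le\frac{3\sqrt3}{16}(a^2+b^2)^2$,
$$\mathcal D(F)\le\frac{3\pi}{\kappa_c}s^{-3/2}\big(\|\nabla F\|_2^2+s\|F\|_2^2\big)^2. \tag{4.2}$$

To transfer this to the torus, fix $\delta>0$. Choose $\varphi\in C_c^\infty((0,1)^3)$ with $0\le\varphi\le1$ and $\int\varphi^4>1-\delta$. The function $K(x)=\int\varphi(y)^2\varphi(y+x)^2dy$ exceeds $1-\delta$ near $0$.

For $\psi\in\mathcal B_s$ put $F_z=\varphi\,\psi(\cdot+z)$ and $g(x)=\int_{\mathbb T^3}|\psi(z)|^2|\psi(z+x)|^2dz$. Then
$$\int_{\mathbb T^3}\mathcal D(F_z)\,dz=\int_{\mathbb R^3}\frac{K(x)}{|x|}g(x)\,dx .$$
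The periodic Coulomb kernel is at most $|x|^{-1}+C$ on $[-\frac12,\frac12]^3$. Therefore
$$\sum_{k\ne0}\frac{4\pi}{|k|^2}|\rho_k(\psi)|^2\le\frac1{1-\delta}\int_{\mathbb T^3}\mathcal D(F_z)\,dz+C_\delta s^{-2}.$$
Moreover $\|\nabla F_z\|_2^2+s\|F_z\|_2^2\le1+C_\delta s^{-1/2}$.

If $\kappa'>\lambda\kappa(w)$, then $v_k\le4\pi\kappa'/|k|^2$ for all but finitely many $k$. The exceptions contribute $O(s^{-2})$. By (4.2) and (3.1), $\limsup2\Sigma_sI(s)\le\lambda\kappa(w)/\kappa_c<1$. ∎

**Lemma 4.3 (low frequencies).** *If $\lambda$ is admissible and $R\le R_*$, then $\log\mathbb Q[e^{-\lambda Y_R}]\le C(\log R)^6$.*

*Proof. Step 1: reduction to a random potential.* Let $n_k=\varepsilon\sum_je^{-ikx_j}$. Then
$$V_R=\tfrac12\sum_{|k|\le R}\hat w(k)\big(|n_k|^2-\varepsilon^2N-B_\varepsilon(k)\big).$$
Let $X$ have components $\sqrt{2v_k}\operatorname{Re}n_k$ and $\sqrt{2v_k}\operatorname{Im}n_k$, with one $k$ from each pair $\pm k$ in $0<|k|\le R$. By (2.1),
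$$-\lambda V_R\le\tfrac12|X|^2+C\log R+C\varepsilon^2NR^{d-\beta},\qquad\varepsilon|\nabla X|^2\le C\varepsilon^3NR^{d+2-\beta}.$$
The two terms containing $N$ are $O(1)$ if $R\le\varepsilon^{-1/2}$, and $O(\ell^6)$ otherwise. In both cases they are $O((\log R)^6)$.

Also $y\cdot X=\varepsilon\sum_j\sigma(x_j)$, where $\sigma$ is the real centred Gaussian field with covariance $\sum_{|k|\le R}v_ke^{ik(x-x')}$. By Lemma 3.2 it suffices to prove
$$\mathbb EZ_N[\sigma]\le CR^CZ_N^0. \tag{4.3}$$

*Step 2: the binding energy of $\sigma$.* Let
$$t_s=\sup\operatorname{spec}T_s(\sigma)=\sup_{\psi\in\mathcal B_s}\int\sigma|\psi|^2 .$$
This is the supremum of a centred Gaussian process whose variances are at most $\Sigma_s$.

Write $\sigma=\operatorname{div}b$ with $b=\nabla\Delta^{-1}\sigma$. Then $\mathbb E\|b\|_6\le C(\sum_{k\ne0}v_k|k|^{-2})^{1/2}\le C$. On $\mathcal B_s$,
$$\Big|\int\sigma|\psi|^2\Big|\le2\|b\|_6\|\psi\|_3\|\nabla\psi\|_2\le Cs^{-1/4}\|b\|_6 .$$
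So $\mathbb Et_s\le Cs^{-1/4}$. For fixed small $\eta$ and large $s$, Gaussian concentration gives
$$\mathbb P(t_s>1-\eta)\le\exp\big(-(1-2\eta)^2/(2\Sigma_s)\big).$$

By Lemma 4.2 we can fix $\eta>0$ and an integer $s_0$, independent of $R$, such that for $s\ge s_0$
$$\mathbb P(t_s>1-\eta)^{1-\eta}\le e^{-(1+\eta)I(s)},\qquad\mathbb E\exp\frac{\|T_s(\sigma)\|_2^2}{2\eta^2}\le\exp\Big(C\sum_{|k|\le R}v_kB_0(k)\Big)\le R^C .$$
The second bound holds because, by (2.3), $\|T_s(\sigma)\|_2^2$ is a sum of independent exponential variables whose means tend to zero uniformly as $s\to\infty$.

*Step 3: choice of the chemical potential.* Apply Lemma 3.1 with the least integer $s\ge s_0$ for which $t_s\le1-\eta$. If this integer exceeds $s_0$, then $t_{s-1}>1-\eta$. Hölder's inequality with exponents $1/\eta$ and $1/(1-\eta)$ gives
$$\frac{\mathbb EZ_N[\sigma]}{Z_N^0}\le CR^C\Big(1+\sum_{s>s_0}e^{Cs+I(s)-(1+\eta)I(s-1)}\Big).$$
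The series converges by (3.1). This proves (4.3). ∎

**Proposition 4.4.** *If $\lambda$ is admissible, then $\sup_\Lambda\mathbb Q[e^{-\lambda Y_\Lambda}]\le C$ and $\operatorname{Tr}e^{-H_0-\lambda V}\le CZ_N^0$.*

*Proof.* Let first $\Lambda\le R_*$. Take $p=R^\vartheta$ in (4.1), with $\vartheta>0$ small. This gives $\mathbb Q(|Y_\Lambda-Y_R|>1)\le e^{-R^\vartheta}$ for large $R\le\Lambda$.

Choose an admissible $\lambda'>\lambda$. For large $t$ take $R=\min(\Lambda,t^{2/\vartheta})$. By Lemma 4.3,
$$\mathbb Q(-Y_\Lambda>t+1)\le\mathbb Q(-Y_R>t)+\mathbb Q(|Y_\Lambda-Y_R|>1)\le e^{-\lambda't+C(\log t)^6}+e^{-t^2}.$$
This proves the first bound for $\Lambda\le R_*$ and every admissible $\lambda$. Hölder's inequality and Lemma 4.1 extend it to all $\Lambda$. The second bound follows from (2.4). ∎

## 5. Proof of Theorem 1(a) and (c)

### The partition function

Fix $R$. The function
$$g(\tau)=\mathbb Q[V_R(\omega_0)V_R(\omega_\tau)]=\operatorname{Tr}\big(V_Re^{-\tau H_0}V_Re^{-(1-\tau)H_0}\big)/Z_N^0$$
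is convex, by the spectral theorem. Moreover $-g'(0)=\varepsilon\operatorname{Tr}(|\nabla V_R|^2\Gamma_N^0)\le C_R\varepsilon^5N^3\to0$. Thus
$$\mathbb Q\big[|V_R(\omega_\tau)-V_R(\omega_0)|^2\big]=2(g(0)-g(\tau))\to0$$
uniformly in $\tau$. By Lemma 2.2 and Section 2.2, $Y_R$ converges in law to $W_{0,R}$ under $\nu_m$.

By (2.4) we can choose $\Lambda_\varepsilon\ge R_*$ with $\mathbb Q[e^{-Y_{\Lambda_\varepsilon}}]-Z_N/Z_N^0\to0$. Letting $R\to\infty$ and using (2.6), (4.1) and Lemma 4.1, we see that $Y_{\Lambda_\varepsilon}$ converges in law to $W$ under $\nu_m$.

By Proposition 4.4 with some $\lambda>1$, the variables $e^{-Y_{\Lambda_\varepsilon}}$ are uniformly integrable. Hence $z(m)<\infty$, and (a) holds.

### The state

Let $\tilde z=\int e^{-U_\varepsilon}d\nu^\varepsilon$, so that $\tilde\Gamma_N=\tilde z^{-1}\int P_ue^{-U_\varepsilon}d\nu^\varepsilon$. For every $w$ satisfying (1.1), we claim
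$$\tilde z\le\frac{Z_N}{Z_N^0},\qquad\tfrac12\|\tilde\Gamma_N-\Gamma_N\|_1^2\le\log\frac{Z_N}{\tilde zZ_N^0}. \tag{5.1}$$

Let $F=\min(e^{-U_\varepsilon},K)/z_K$, normalised to be a probability density for $\nu^\varepsilon$, and let $\Gamma_F=\int FP_u\,d\nu^\varepsilon$. This state is bounded by a multiple of $\Gamma_N^0$, so it has finite energy. By (3.3),
$$\mathcal H(\Gamma_F|\Gamma_N)=\mathcal H(\Gamma_F|\Gamma_N^0)+\int FU_\varepsilon\,d\nu^\varepsilon+\log\frac{Z_N}{Z_N^0}\le\log\frac{Z_N}{z_KZ_N^0}.$$
Pinsker's inequality and $K\to\infty$ give (5.1).

Put $F_\varepsilon=D_\varepsilon e^{-U_\varepsilon(u^\varepsilon)}$ and $F_0=D_0e^{-W(u^0)}$. By (2.6) and (2.8), $F_\varepsilon\to F_0$ in probability. By Proposition 4.4 and (5.1) applied to $\lambda w$, the variables $F_\varepsilon$ are bounded in $L^\lambda$ for some $\lambda>1$. So
$$F_\varepsilon\to F_0\quad\text{in }L^r(\mathbb P)\text{ for some }r>1. \tag{5.2}$$
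In particular $\tilde z\to z(m)$. Now (a) and (5.1) give (c).

## 6. Proof of Theorem 1(b)

**Step 1: the trial state.** We have
$$\gamma^{(n)}_{\tilde\Gamma_N}=\mathbb E\big[G_\varepsilon|(u^\varepsilon)^{\otimes n}\rangle\langle(u^\varepsilon)^{\otimes n}|\big],\qquad G_\varepsilon=\frac{F_\varepsilon}{\mathbb EF_\varepsilon}\,\frac{\varepsilon^nN!}{(N-n)!\,S^n}.$$
By (5.2), $G_\varepsilon\to F_0/\mathbb EF_0$ in some $L^r$ with $r>1$.

The Hilbert–Schmidt inner product of the operators at $\varepsilon$ and $\delta$ equals $\mathbb E[G_\varepsilon G'_\delta|\langle u^\varepsilon,u'^\delta\rangle|^{2n}]$, where primes denote an independent copy. Since $\sum c_0^2<\infty$, the variables $\langle u^\varepsilon,u'^\delta\rangle$ converge in every $L^p$ as $\varepsilon,\delta\to0$.

So the inner products converge, and the sequence is Cauchy. Its Fourier matrix elements identify the limit as the operator in (b). The case $w=0$ shows in particular that $\|\gamma^{(n)}_{\Gamma_N^0}\|_2\le C_n$.

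**Step 2: an a priori bound.** We show that
$$\|\gamma^{(n)}_{\Gamma_N}\|_2\le C_n\quad\text{for all }n. \tag{6.1}$$

Regard $\mathfrak H_N\otimes\mathfrak H_N$ as the sector $J_3=0$ of $2N$ bosons with an internal spin $1/2$. Let $a_k,b_k$ be the annihilation operators of the two copies. Then $J_+=\sum_ka_k^*b_k$ and $J_-=J_+^*$. Let $J\in\{0,\dots,N\}$ be the total spin, with spectral projections $\Pi_j$.

On this sector $J_+^nJ_-^n=(J+n)!/(J-n)!$, understood as $0$ when $J<n$. Normal ordering the $b$'s gives, for any state $\Gamma$ on $\mathfrak H_N$,
$$\varepsilon^{2n}\operatorname{Tr}\Big[\frac{(J+n)!}{(J-n)!}\,\Gamma\otimes\Gamma\Big]=\sum_{j=0}^n\binom nj^2(n-j)!\,\frac{(N-j)!}{(N-n)!}\,\varepsilon^{2(n-j)}\|\gamma_\Gamma^{(j)}\|_2^2 .$$
Since $\varepsilon^2N\le1$, uniform bounds on all $\|\gamma^{(n)}_\Gamma\|_2$ are equivalent to uniform bounds on all moments of $\varepsilon J$ in $\Gamma\otimes\Gamma$. By Step 1, these hold for $\Gamma_N^0$.

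Write $\mathbf H=H\otimes1+1\otimes H=\mathbf H_0+\mathbf V$, and let $A=n\log(1+\varepsilon J)$. It remains to prove
$$\operatorname{Tr}(e^Ae^{-\mathbf H})\le C_n(Z_N^0)^2. \tag{6.2}$$

The operator $\mathbf H_0$ commutes with $J$. Let $\varsigma_i$ be the third Pauli matrix of particle $i$. Then
$$\mathbf V+2E_\varepsilon=\varepsilon^2\sum_{i<j}w(x_i-x_j)\frac{1+\varsigma_i\varsigma_j}2 .$$
This is a sum of tensor operators of rank at most two under spin rotations. So $\Pi_j\mathbf V\Pi_{j'}=0$ for $|j-j'|>2$. Also $\pm(\mathbf V+2E_\varepsilon)\le C\varepsilon N\mathbf H_0$, because $\pm w\le Ch$.

Let $A_j$ be the value of $A$ on the range of $\Pi_j$. For $0\le\tau\le1$,
$$\operatorname{Re}\big(e^{\tau A}\mathbf He^{-\tau A}\big)-\mathbf H=\sum_{0<|j-j'|\le2}\big(\cosh(\tau(A_j-A_{j'}))-1\big)\Pi_j\mathbf V\Pi_{j'}\ge-\delta\mathbf H_0, \tag{6.3}$$
with $\delta=C_n\varepsilon^3N=O(\varepsilon^{3/2})$. Indeed, the coefficients are $O(\varepsilon^2)$, and for fixed $j-j'$ the blocks have orthogonal domains and orthogonal ranges.

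In finite dimensions, $U(\tau)=e^{\tau A}e^{-\tau\mathbf H}$ solves $U'=G(\tau)U$ with $G(\tau)=A-e^{\tau A}\mathbf He^{-\tau A}$. So $U(1)$ is the limit, as $K\to\infty$, of the ordered products
$$\prod_{j\le K}e^{i\operatorname{Im}G(j/K)/K}\,e^{\operatorname{Re}G(j/K)/K}.$$
Hölder's inequality for Schatten norms gives $\|U(1)\|_1\le\sup_\tau\operatorname{Tr}e^{\operatorname{Re}G(\tau)}$.

Apply this to the compressions to the subspaces $\{\mathbf H_0\le E\}$, which are invariant under $J$. As $E\to\infty$ the compressed semigroups converge strongly. Fatou's lemma, min–max and (6.3) then yield
$$\operatorname{Tr}(e^Ae^{-\mathbf H})\le\operatorname{Tr}e^{-\mathbf H+\delta\mathbf H_0+A}.$$

Take an admissible $\lambda>1$, and define $r$ by $1/\lambda+2/r=1$. By convexity of $\log\operatorname{Tr}\exp$, the right side is at most
$$\big(\operatorname{Tr}e^{-\mathbf H_0-\lambda\mathbf V}\big)^{1/\lambda}\big(\operatorname{Tr}e^{-(1-r\delta)\mathbf H_0}\big)^{1/r}\big(\operatorname{Tr}e^{-\mathbf H_0+rA}\big)^{1/r}.$$
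Each trace is at most $C_n(Z_N^0)^2$:

- The first is bounded by Proposition 4.4.
- The second is bounded by (3.2) and (2.5), since $\log\Xi((1-r\delta)h)-\log\Xi(h)\le C\delta\varepsilon^{-d/2}\le C$.
- The third is a moment of $1+\varepsilon J$ in the free state, multiplied by $(Z_N^0)^2$.

This proves (6.2). Since $Z_N\ge cZ_N^0$ by (a), (6.1) follows.

**Step 3: comparison.** Let $O$ be a self-adjoint operator on $\mathfrak H_n$ with $\|O\|_2\le1$. Put $\Theta=\varepsilon^n\sum O_{i_1\dots i_n}$, summed over distinct indices. Then $\operatorname{Tr}\Theta\Gamma=\operatorname{Tr}O\gamma_\Gamma^{(n)}$.

Sort the terms of $\Theta^2$ by the number $j$ of shared indices. Each resulting $(2n-j)$-body kernel has Hilbert–Schmidt norm at most $1$, by Cauchy–Schwarz. Thus
$$\|\Theta\sqrt\Gamma\|_2^2\le C_n\sum_{j=0}^n\varepsilon^j\|\gamma_\Gamma^{(2n-j)}\|_2 .$$
By Steps 1 and 2 this is bounded for $\Gamma_N$ and $\tilde\Gamma_N$. Write
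$$\Gamma_N-\tilde\Gamma_N=\Gamma_N^{1/2}\big(\Gamma_N^{1/2}-\tilde\Gamma_N^{1/2}\big)+\big(\Gamma_N^{1/2}-\tilde\Gamma_N^{1/2}\big)\tilde\Gamma_N^{1/2}$$
and take the supremum over $O$. The Powers–Størmer inequality and (c) give
$$\big\|\gamma^{(n)}_{\Gamma_N}-\gamma^{(n)}_{\tilde\Gamma_N}\big\|_2\le C_n\big\|\Gamma_N^{1/2}-\tilde\Gamma_N^{1/2}\big\|_2\le C_n\|\Gamma_N-\tilde\Gamma_N\|_1^{1/2}\to0 .$$
With Step 1, this proves (b). ∎

## 7. Proof of Theorem 2

We treat the classical and quantum statements together. Let $L\to\infty$. Either $\varepsilon=0$ throughout, in which case we put $U_0=W$, or $(\varepsilon,N)$ satisfies (1.2) and $\varepsilon L^2\to0$. We show that there is $c_\kappa>0$ such that, eventually,
$$\log\int e^{-U_\varepsilon}d\nu^\varepsilon\ge c_\kappa L^3. \tag{7.1}$$

For $\varepsilon=0$ this gives $z(m)=\infty$. For the quantum statement, suppose that $\log(Z_N/Z_N^0)\le o(\varepsilon^{-3/2})$ along a subsequence. Then $L$ can be chosen so that (7.1) contradicts (5.1). So (7.1) implies the theorem.

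**The trial measure.** By scaling,
$$\sup_{\|\Phi\|_2=1}\Big(\frac\kappa2\mathcal D(\Phi)-\|\nabla\Phi\|_2^2\Big)=\frac{e_{\rm P}\kappa^2}4>\frac{16\pi^2}3 .$$
So we can fix $\Phi$ with $\hat\Phi\in C_c^\infty(\mathbb R^3\setminus\{0\})$, $\|\Phi\|_2<1$ and
$$2c_\kappa:=\frac\kappa2\mathcal D(\Phi)-\|\nabla\Phi\|_2^2-\frac{16\pi^2}3>0 .$$

Let $\phi$ be the periodisation of $L^2\Phi(Lx)$. Its Fourier support lies in $|k|\asymp L$. Note that $c_\varepsilon/c_0\to1$ uniformly on $|k|\le CL$, for each fixed $C$. Riemann sums give
$$\|\phi\|_2^2\sim L\|\Phi\|_2^2,\qquad\sum_k\frac{|\phi_k|^2}{c_\varepsilon(k)}\sim L^3\|\nabla\Phi\|_2^2,\qquad\frac12\sum_k\hat w|\rho_k(\phi)|^2\sim-\frac\kappa2\mathcal D(\Phi)L^3. \tag{7.2}$$

Put $s=(4\pi L)^2$. Let $c'(k)=c_\varepsilon(k)/(1+sc_\varepsilon(k))$ for $k\ne0$, and $c'(0)=0$. Define $\mathbb P'$ by changing only the law of $(\xi_k)_{k\ne0}$, so that the nonzero modes of $u^\varepsilon$ become $\phi+\zeta$, with $\zeta$ centred Gaussian of covariance $c'$. Its relative entropy is
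$$\mathcal H(\mathbb P'|\mathbb P)=\sum_{k\ne0}\Big(\frac{|\phi_k|^2}{c_\varepsilon}+\log(1+sc_\varepsilon)-\frac{sc_\varepsilon}{1+sc_\varepsilon}\Big).$$
The last two terms together increase with $c_\varepsilon$. So their sum is at most $sI'(s)-I(s)\sim s^{3/2}/(12\pi)$. Hence
$$\mathcal H(\mathbb P'|\mathbb P)\le\Big(\|\nabla\Phi\|_2^2+\frac{16\pi^2}3+o(1)\Big)L^3. \tag{7.3}$$

**The mass.** Under $\mathbb P'$, the variable $a_\varepsilon$ has bounded variance. Its mean is
$$O(1)-\|\phi\|_2^2+\sum_{k\ne0}(c_\varepsilon-c').$$
The last sum is asymptotic to $I'(s)\sim L$. So $a_\varepsilon/L\to1-\|\Phi\|_2^2>0$ in probability. In particular $D_\varepsilon\ge e^{-CL}$ with probability tending to one.

**The energy.** All bounds in this paragraph hold in $\mathbb P'$-probability, and sums run over $k\neq0$. Write
$$\rho_k(u^\varepsilon)=\rho_k(\phi)+\rho_k(\zeta)+r_k,$$
where $r_k$ collects the cross terms between $\phi$, $\zeta$ and the zero mode. Both $\|\phi\|_2^2$ and $a_\varepsilon$ are $O(L)$. The last bound in (2.1), the support of $\hat\phi$, and $B_0(k)\le C/|k|$ give
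$$\sum|k|^{-3/2}|r_k|^2=O(L),\qquad\sum|k|^{-3/2}|\rho_k(\phi)|^2=O(L^{7/2}),\qquad\sum|k|^{-5/2}|\rho_k(\zeta)|^2=O(1).$$
By Cauchy–Schwarz,
$$W_\varepsilon(u^\varepsilon)=\tfrac12\sum\hat w|\rho_k(\phi)|^2+W_\varepsilon(\zeta)+O(L^{9/4}).$$
The variable $W_\varepsilon(\zeta)$ has bounded variance by (2.7). Its mean is $O(s)=O(L^2)$, by $0\le c_\varepsilon-c'\le sc_0^2$ and (2.1). With (7.2) and (2.8), we get $L^{-3}U_\varepsilon(u^\varepsilon)\to-\frac\kappa2\mathcal D(\Phi)$.

**Conclusion.** There are therefore events $\Omega$ with $\mathbb P'(\Omega)\to1$ on which
$$D_\varepsilon e^{-U_\varepsilon}\ge\exp\big((\tfrac\kappa2\mathcal D(\Phi)-o(1))L^3\big).$$
The entropy inequality gives $\log\mathbb P(\Omega)\ge-(\mathcal H(\mathbb P'|\mathbb P)+\log2)/\mathbb P'(\Omega)$. Together with (7.3) and $\mathbb ED_\varepsilon\le2$, this proves (7.1). ∎

## 8. Proof of Corollary 3

Put $N(m)=\lfloor(m+\varrho_\varepsilon)/\varepsilon\rfloor$. Then
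$$\Xi^{-1}\sum_N\chi(\varepsilon N-\varrho_\varepsilon)Z_N=\int\chi\big(\varepsilon N(m)-\varrho_\varepsilon\big)\frac{Z_{N(m)}}{\varepsilon\,\Xi}\,dm .$$
By Theorem 1 and (2.5), the integrand tends to $\chi(m)f(m)z(m)$ for almost every $m$. It is uniformly bounded for small $\varepsilon$, since Theorem 1 and (2.5) hold along every sequence (1.2) and $\chi$ has compact support.

Dominated convergence and $\mu_0=\int f(m)\nu_m\,dm$ give the first claim. The same argument, with the extra factor $\gamma^{(n)}_{\Gamma_{N(m)}}$, gives the convergence of the density matrices. The last claim follows from Theorem 2 and Fatou's lemma. ∎

## References

1. J. Bourgain, *Invariant measures for the Gross–Pitaevskii equation*, J. Math. Pures Appl. 76 (1997).
2. D. Brydges, G. Slade, *Statistical mechanics of the 2-dimensional focusing nonlinear Schrödinger equation*, Comm. Math. Phys. 182 (1996).
3. V. D. Dinh, N. Rougerie, *From bosonic canonical ensembles to non-linear Gibbs measures*, arXiv:2412.13597.
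4. S. Farhat, A. Rout, *A perturbative microscopic derivation of the focusing $\Phi^6_1$ measure with rough cut-off*, arXiv:2607.20400.
5. J. Fröhlich, A. Knowles, B. Schlein, V. Sohinger, *The mean-field limit of quantum Bose gases at positive temperature*, J. Amer. Math. Soc. 35 (2022).
6. J. Fröhlich, A. Knowles, B. Schlein, V. Sohinger, *The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas*, J. Eur. Math. Soc. 27 (2025).
7. J.-M. Lévy-Leblond, *Nonsaturation of gravitational forces*, J. Math. Phys. 10 (1969).
8. M. Lewin, P. T. Nam, N. Rougerie, *Classical field theory limit of many-body quantum Gibbs states in 2D and 3D*, Invent. Math. 224 (2021).
9. H. Liang, *An upper-symbol approach to $\Phi^4_d$ limits of Bose gases*, arXiv:2609.26518; see also arXiv:2607.23041.
10. E. H. Lieb, *Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation*, Stud. Appl. Math. 57 (1977).
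11. L. Lü, P. T. Nam, R. Zhu, *Derivation of the focusing $\Phi^6_1$ measure in the optimal mass regime from many-body quantum Gibbs states*, arXiv:2605.25755.
12. S. J. Miyake, *Strong-coupling limit of the polaron ground state*, J. Phys. Soc. Japan 38 (1975).
13. P. T. Nam, Z. Yang, X. Zhu, *$\mathcal P(\Phi)_2$ theory from many-body quantum Gibbs states*, arXiv:2607.23084.
14. P. T. Nam, R. Zhu, X. Zhu, *$\Phi^4_3$ theory from many-body quantum Gibbs states*, arXiv:2502.04884.
15. P. T. Nam, R. Zhu, X. Zhu, *Derivation of Gibbs measure from Gibbs state with the fractional Bessel interaction in two dimensions*, arXiv:2604.21583.
16. E. Nelson, *A quartic interaction in two dimensions*, in Mathematical Theory of Elementary Particles, MIT Press, 1966.
17. T. Oh, M. Okamoto, L. Tolomeo, *Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity*, Mem. Amer. Math. Soc., no. 1529 (2024).
18. T. Oh, P. Sosoe, L. Tolomeo, *Optimal integrability threshold for Gibbs measures associated with focusing NLS on the torus*, Invent. Math. 227 (2022).
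19. A. Rout, V. Sohinger, *A microscopic derivation of Gibbs measures for the 1D focusing cubic nonlinear Schrödinger equation*, Comm. Partial Differential Equations 48 (2023); and the quintic case, SIAM J. Math. Anal. 57 (2025).
20. V. Sohinger, *A microscopic derivation of Gibbs measures for nonlinear Schrödinger equations with unbounded interaction potentials*, Int. Math. Res. Not. 2022, no. 19.
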